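\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.2cm]{geometry}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rk}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hW}{\widehat W}
\newcommand{\hU}{\widehat U}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{conj}{Conjecture}
\newtheorem*{main}{Main Theorem}
\numberwithin{equation}{section}
\title{\bf Entire curves and generic hypersurfaces\\ of degree $n+O(\sqrt n)$ in $\PP^n(\C)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a Second Main Theorem with truncation level one whose degree bound and coefficient both agree asymptotically with the conjectured ones. For every $\delta>0$ there is a constant $C$ such that, if $n\ge C$ and $D\subset\PP^n(\C)$ is a generic hypersurface of degree $d\ge n+C\sqrt n$, then every algebraically nondegenerate entire curve $f$ satisfies
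\[
(1-\delta)(d-n-1)\,T_f(r)\le N_f^{[1]}(r,D)
\]
outside a set of radii of finite measure. Generic refers to a Zariski open set, and the growth of $f$ is arbitrary.
\end{abstract}

\noindent\textbf{\textit{Keywords:}} Nevanlinna theory, Second Main Theorem, Griffiths' conjecture, jet differential, Harder--Narasimhan filtration

\noindent\textbf{\textit{Mathematics Subject Classification:}} 32H30, 32Q45, 14J70

\section{Introduction and the main result}

Let $f=[f_0:\dots:f_n]\colon\C\to\PP^n(\C)$ be an entire curve, and let $D=\{Q=0\}$ be a hypersurface of degree $d$ not containing it. With $\omega$ the Fubini--Study form, the \textsl{order function} and the \textsl{counting function truncated at level $k$} are
\[
T_f(r)=\int_1^r\frac{dt}{t}\int_{|z|<t}f^*\omega,\qquad
N_f^{[k]}(r,D)=\int_1^r\frac{dt}{t}\sum_{|z|<t}\min\{k,\ord_zQ(f)\}.
\]
We write $S_f(r)$ for a term which is $O(\log T_f(r)+\log r)$ outside a set of finite measure. Our reference for Nevanlinna theory is \cite{NW}.

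The First Main Theorem bounds $N_f^{[k]}(r,D)$ from above by $d\,T_f(r)+O(1)$. In the other direction, Cartan \cite{Car} showed that $(d-n-1)T_f(r)\le\sum N_f^{[n]}(r,H_i)+S_f(r)$ for $d$ hyperplanes in general position and linearly nondegenerate $f$. The same coefficient is expected for a single hypersurface when $f$ is \textsl{algebraically nondegenerate}, that is, has Zariski dense image \cite[\S4.10]{NW}.

\begin{conj}[Griffiths, Vojta]
If $D$ is smooth and $f$ is algebraically nondegenerate, then $(d-n-1-o(1))T_f(r)\le N_f^{[1]}(r,D)$ outside a set of finite measure.
\end{conj}

Using Darondeau's jet differentials \cite{Dar}, Huynh, Vu and Xie \cite{HVX} proved for such $f$ that
\begin{equation}\label{hvx}
T_f(r)\le N_f^{[1]}(r,D)+S_f(r)
\end{equation}
when $D$ is generic of degree $d\ge15(5n+1)n^n$. Brotbek and Deng \cite{BD} removed the nondegeneracy assumption in higher degree. For the degeneracy of entire curves lying in a generic hypersurface, polynomial degree bounds are due to B\'erczi and Kirwan \cite{BK}, whose bound has order $n^4$, and to Cadorel \cite{Cad}.

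Recently Guo, Hou and Xie settled the Conjecture for surfaces \cite{GHX2}. They also showed that, for large $n$, the complement of Lebesgue almost every hypersurface of degree $d\ge2n+1$ is hyperbolic \cite{GHX1}. They point out in \cite{GHX2} that for $n\ge3$ a Second Main Theorem in low degree remains open, in particular for $d=2n+1$. For large $n$ we obtain one well below this degree.

\begin{main}
For every $\delta\in(0,1)$ there is a constant $C$ with the following property. Let $n\ge C$ and
\[
d\ge n+C\sqrt n.
\]
For $D$ in a nonempty Zariski open set of hypersurfaces of degree $d$ in $\PP^n(\C)$, every algebraically nondegenerate entire curve $f$ satisfies
\[
(1-\delta)(d-n-1)\,T_f(r)\le N_f^{[1]}(r,D)
\]
for all $r$ outside a set of finite Lebesgue measure.
\end{main}

Taking $\delta=1/2$, and quoting \cite{HVX} in the finitely many remaining dimensions, we get:

\begin{cor}
There is an absolute constant $C$ such that, for every $n$, estimate \eqref{hvx} holds for generic $D$ of degree $d\ge n+C\sqrt n$ and all algebraically nondegenerate $f$.
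\end{cor}

We do not prove the Conjecture itself: the genericity of $D$, the factor $1-\delta$ and the term $C\sqrt n$ remain. The constants are large, so nothing new is claimed in small dimension.

As in Siu's strategy \cite{Siu}, we construct a jet differential and differentiate it in directions which move $D$. If the estimate fails, this forces $f$ to lie on a slowly moving algebraic curve of degree $O(\sqrt n)$. A second jet differential shows that this curve is a rational normal curve and moves very slowly. We then conclude with a Second Main Theorem in one variable.

Several ideas come from earlier work. The count in Section~\ref{secjet} is an elementary quantitative form of Demailly's averaging over jet orders \cite{Dem}. That such averaging can give the coefficient one in front of $N^{[1]}$ appears in \cite{GHX2}. Comparing two bounds for the height of a space of functionals which contains the evaluation at $f$ is the method of \cite{GHX1}, and Lemma~\ref{contract} is a variant of their lower bound. The role of curves of low degree is familiar from the algebraic methods of Clemens, Ein and Voisin, see \cite{Voi,CR} and, over function fields, \cite{Abe}. Slopes are used as in Faltings--W\"ustholz \cite{FW}.

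\section{Heights and jet bundles along an entire curve}

\subsection{Places and heights}

From now on $n\ge2$, $D$ is smooth and $f$ is algebraically nondegenerate, so that $\log r=o(T_f(r))$. Limits in $r$ are taken along a fixed ultrafilter which contains the complement of every set of finite measure. It can be chosen to contain any given set of infinite measure. Put
\[
\tau=\lim N_f^{[1]}(r,D)/T_f(r),\qquad \rho=d-\tau .
\]
It therefore suffices to prove that $\tau>(1-\delta)(d-n-1)$.

Let $x=(1,f_1/f_0,\dots,f_n/f_0)$, and let $K$ be the field generated over $\C$ by the coordinates of $x$ and all their derivatives. Each $z\in\C$ gives an \textsl{interior place} $|g|=\exp(-\ord_zg)$ and a \textsl{boundary place} $|g|=|g(z)|$. For a function $\lambda$ on places, set
\[
\int\lambda=\lim\frac1{T_f(r)}\Big(\sum_{|z|<r}\lambda_{\rm int}(z)\log\frac r{\max(1,|z|)}+\int_0^{2\pi}\lambda_{\rm bd}(re^{i\theta})\frac{d\theta}{2\pi}\Big).
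\]
The \textsl{measure} of a set of interior places is the integral of its indicator function. We write $A\lesssim B$ if $\int\log^+(A/B)=0$, and $A\asymp B$ if also $B\lesssim A$. Jensen's formula gives $\int\log|g|=0$ for $g\in K^*$. The logarithmic derivative lemma gives $|g'|\lesssim|g|$ at boundary places.

All this extends to the algebraic closure $\overline K$, whose elements are algebroid functions \cite{Sel}. One averages over the sheets of a ramified cover, normalizes $\ord(z-z_0)=1$, and differentiates with respect to $z$.

The \textsl{height} of a nonzero tuple $g$ is $h(g)=\int\log\|g\|$, with the maximum norm. Thus $h(x)=1$. The height of a single function $g$ is that of $(1,g)$. The height of a polynomial, a subspace or a projective curve is that of its coefficients, Pl\"ucker coordinates or Chow form. By Gauss's lemma $\|FG\|\asymp\|F\|\|G\|$, so $h(FG)=h(F)+h(G)$.

\begin{lem}\label{spec}
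Let $F$ be a tuple of polynomials in $K[w_1,\dots,w_s]$ without common factor. Then $h(F(w))=h(F)$ for almost every $w\in\C^s$.
\end{lem}

\begin{proof}
Scale the coefficients to be entire without common zero. The zero set of $F$ in $\C\times\C^s$ then has codimension at least two, so for almost every $w$ interior places contribute nothing to $h(F)-h(F(w))$. Let $m(r,w)$ be the mean of $\log(\|F\|/\|F(w)\|)$ on $|z|=r$. For small $c>0$, the integral of $(\|F\|/\|F(w)\|)^c$ over a ball in $\C^s$ is bounded independently of $z$. By convexity, the integral of $\exp(c\,m(r,w))$ is bounded independently of $r$. So the part of the ball where $m(r,w)\ge\eps T_f(r)$ has volume $O(\exp(-c\eps T_f(r)))$. This is integrable in $r$, and Fubini's theorem concludes.
\end{proof}

Let $\Gamma\subset\PP^n_K$ be an integral curve. Apply the lemma to $x$ and to the Chow form of $\Gamma$. For almost every triple $\pi=(\ell,\ell_1,\ell_2)$ of constant linear forms, the equation $F$ of the plane curve $\pi(\Gamma)$ satisfies
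\begin{equation}\label{proj}
h(F)=h(F|_{\ell=0})=h(\Gamma),\qquad h(\pi x)=h(\ell_1x,\ell_2x)=1 .
\end{equation}

\subsection{Bundles and slopes}

A \textsl{model} is a smooth projective variety $Y$ with $\C(Y)\subset K$. It carries a Zariski dense entire curve $f_Y$. A \textsl{bundle} is the $K$-vector space $E$ attached to a vector bundle on some model. Pulling back by $f_Y$ gives it a norm at each place: the unit ball at an interior place consists of the holomorphic sections, and a Hermitian metric is used at boundary places. Put $\deg E=-\int\log\|e_1\wedge\dots\wedge e_r\|$ for any basis.

Every subspace of $E$ is a subbundle on a larger model, so subspaces and quotients are bundles. A subspace $U$ of a trivial bundle has degree $-h(U)\le0$. A linear map $\psi$ is \textsl{bounded} if $\|\psi\|\lesssim1$. In that case $\deg(E/\ker\psi)\le\deg\psi(E)$.

For $w\in\mathbb R$, the function $\deg U-w\rk U$ on subspaces of $E$ is bounded above and supermodular. Consider the largest rank in which its supremum is approached. Two subspaces of this rank which are close enough to the supremum must coincide, since otherwise their sum would contradict maximality. So there is a largest maximizer $E^{\ge w}$. These subspaces form the Harder--Narasimhan filtration, with extreme slopes $\mu_{\max}$ and $\mu_{\min}$, and $E^{\ge w}$ is the largest subspace with $\mu_{\min}\ge w$. We shall use freely that
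\begin{equation}\label{tensor}
\mu_{\max}(E\otimes E')\le\mu_{\max}(E)+\mu_{\max}(E').
\end{equation}
Indeed, on each model the degree is nonnegative on effective divisors, so it is a movable class. For slopes with respect to a movable class, $\mu_{\max}$ is additive in tensor products \cite[Th.~4.2]{GKP}. Apply this on a model where a given subspace of $E\otimes E'$ is a subbundle.

If a constant hypersurface of degree $a$ meets $\Gamma$ in finitely many points $r_i\in\PP^n(\overline K)$, we have the B\'ezout inequality
\begin{equation}\label{bez}
\textstyle\sum h(r_i)\le a\,h(\Gamma).
\end{equation}
To see it, spread $\Gamma$ out to a family of cycles over a model, with hyperplane class $H$. The right side is the degree of the direct image of $aH^2$. The left side is at most the contribution of the horizontal part of the hypersurface section, and the vertical part contributes nonnegatively.

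\begin{lem}\label{span}
Let $\Gamma\ni x$ be an integral curve over $K$ of degree $e$ with $2e\,h(\Gamma)<1$. Then $\Gamma$ is geometrically irreducible, and its span $\Pi\subset K^{n+1}$ satisfies $\dim\Pi\le e+1$ and $h(\Pi)\le2h(\Gamma)$.
\end{lem}

\begin{proof}
If $\Gamma$ had several geometric components, $x$ would lie on all of them. Then $(\ell_1x:\ell_2x)$ would be a root of the discriminant of $F$, which has height at most $2e\,h(\Gamma)$. This contradicts \eqref{proj}. Now any $e+1$ points of $\Gamma$ span $\Pi$. Choose them in two general hyperplane sections and use \eqref{bez}.
\end{proof}

\subsection{Jet bundles}

Let $L$ be a bundle with underlying space $K$. At each place, a local generator $c$ of $L$ can be chosen from a fixed finite set. Let $J_kL$ be the space of jets $\xi=(\xi^{(0)},\dots,\xi^{(k)})\in K^{k+1}$ with the norm $\max_i|(\xi/c)^{(i)}|$, computed by the Leibniz rule. Up to $\asymp$ this does not depend on $c$, and at boundary places it is $\max_i|\xi^{(i)}/c|$.

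The space $J_kL$ is a bundle. Indeed, if $L$ is generated by sections $g_l$, the norm is equivalent to the quotient norm defined by the products of constant jets with the jets of the $g_l$. In general, multiplication by generating sections of a sufficiently ample $L'$ embeds $J_kL$ isometrically, up to $\asymp$, in a sum of copies of $J_k(L\otimes L')$.

Since $J_kL$ has a filtration with $k+1$ quotients equal to $L$, it is semistable of slope $\deg L$. The derivation of $K$ extends to maps $\partial\colon(J_kL)^*\to(J_{k+1}L)^*$ by $\partial\xi^{(i)}=\xi^{(i+1)}$. On trivial bundles, $\partial$ acts coordinatewise.

\begin{lem}\label{sff}
Let $U$ be a subspace of a direct sum of trivial bundles and bundles $(J_kL)^*$. The $K$-linear surjection $U\to(U+\partial U)/U$ induced by $\partial$ is bounded.
\end{lem}

\begin{proof}
At interior places $\partial$ preserves unit balls. Each nonzero Pl\"ucker coordinate of $U$ determines a basis in echelon form. At a boundary place, the coordinate of largest norm gives a basis which is orthogonal up to constants. Its vectors satisfy $\|\partial u\|\lesssim\|u\|$, by the logarithmic derivative lemma for the finitely many entries of these bases.
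\end{proof}

\section{Second Main Theorem on a moving rational curve}

We need a weak form of Yamanoi's theorem on moving targets \cite{Yam}. As the uniformity of the constants matters, we give a proof, using Steinmetz's Wronskian \cite{Ste}. Let $\overline N(g)$ be the measure of the set of interior places where $g$ vanishes.

\begin{lem}\label{moving}
For $\delta>0$ there are $L$ and $C$ such that, for all distinct $t,a_1,\dots,a_L\in\overline K$,
\[
(1-\delta)L\,h(t)\le\sum_i\overline N(t-a_i)+C\eta .
\]
Here $\eta$ is $\sum h(a_i)$ plus the measure of the set where one of $t,a_1,\dots,a_L$ is ramified over $\C$.
\end{lem}

\begin{proof}
Take $L=s^2$. All bounds below depend only on $s$. Call an element \textsl{small} if its height is $O(\eta)$, and a function $\lambda$ on places small if $\int|\lambda|=O(\eta)$. Differentiation lowers orders by at most one and creates new poles only at ramified places. So derivatives of the $a_i$ of bounded order are small, and $h(1,t,t')\le2h(t)+\eta$. Whenever $t$ is a root of a nonzero polynomial of bounded degree with small coefficients, $t$ is small and we are done.

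Put $\lambda_i^k=\log^+\min_{l\le k}|(t-a_i)^{(l)}|^{-1}$. Then $h(t)\le\overline N(t-a_i)+\int\lambda_i^1+O(\eta)$, so it suffices to prove
\begin{equation}\label{goal}
\textstyle\sum_i\int\lambda_i^1\le5s^{3/2}h(t)+O(\eta).
\end{equation}
Note that $\sum_i\lambda_i^k-\max_i\lambda_i^k$ is small, since the $a_i$ are small and distinct.

Divide the indices into $s$ groups of size $s$. For each group choose a nonzero polynomial $P(X,X')$ of degree at most $\sqrt{2s}$, with small coefficients, which vanishes at the points $(a_i,a_i')$ of the group. If $P(t,t')\ne0$, the group contributes at most $h(P(t,t'))+O(\eta)\le2\sqrt{2s}\,h(t)+O(\eta)$. If this happens for all groups, \eqref{goal} follows.

Otherwise $\Psi(t,t')=0$ for an irreducible factor $\Psi$ of some $P$ over $\C(a_i,a_i')_{i\le L}$. We may assume that $\Psi_2=\partial\Psi/\partial X'$ does not vanish at $(t,t')$, for otherwise $t$ is small. At most $2s$ points $(a_i,a_i')$ are common zeros of $\Psi$ and $\Psi_2$, and they contribute at most $2s\,h(t)+O(\eta)$. If $\Psi(a_i,a_i')\ne0$, then $\lambda_i^1$ is small. For the remaining $i$, differentiating the equation expresses $t^{(l)}$ and $a_i^{(l)}$ by the same rational function of $(t,t')$ and of $(a_i,a_i')$. Its coefficients are small and its denominator is a power of $\Psi_2$. Hence $\lambda_i^1-\lambda_i^k$ is small for bounded $k$. It remains to show that $\sum\int\lambda_i^k\le3h(t)+O(\eta)$ for some bounded $k$.

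Let $V_l$ be the $\C$-span of the monomials of degree at most $l$ in the $a_i$. For some bounded $l$, the dimensions $N$ of $V_l$ and $N'$ of $V_{l+1}$ satisfy $N'\le2N$. Let $\mathcal W$ be the joint Wronskian of monomial bases of $V_{l+1}$ and $tV_l$. If $\mathcal W=0$, then $t$ is small. Otherwise $\log^+|\mathcal W|\le(N+N')\log^+|t|$ up to a small function, as one sees by dividing all entries by $t$ where $|t|>1$. On the other hand $\mathcal W$ is homogeneous of degree $N$ in $t,\dots,t^{(k)}$, with $k=N+N'$, and is unchanged when $t$ is replaced by $t-a_i$. So $N\max_i\lambda_i^k\le\log^+|1/\mathcal W|$ up to a small function. Integration gives the claim.
\end{proof}

\begin{thm}\label{rnc}
For $\delta\in(0,1)$ there is $c>0$ with the following property. Suppose that $x$ lies on a curve $\Gamma$ over $K$ which is a rational normal curve of degree $e$ in its span. If $e^2\le d$, $e\,d\,h(\Gamma)\le c$ and $d-n-1\ge1/c$, then $\tau>(1-\delta)(d-n-1)$.
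\end{thm}

\begin{proof}
Put $h=h(\Gamma)$, and let $r_1,\dots,r_q$ be the distinct points of $\Gamma\cap D$. Spread $\Gamma$ out to a family of smooth rational curves. The family dominates $\PP^n$, because $x\in\Gamma$ and $f$ is nondegenerate. Cut the base down to dimension $n-1$, keeping dominance and the number $q$. The logarithmic Jacobian of the map to $(\PP^n,D)$, restricted to a general fibre, gives $q-2\ge e(d-n-1)$.

Consider any set of $q'$ points $p_i\in\PP^n(\overline K)$ stable under conjugation over $K$. Let $\chi(p_i)$ be the measure of the set where $p_i$ has the same reduction as another $p_l$. This set contains the ramification of $p_i$. On it, the orders of contact of $p_i$ with the other points add up to at least $1/2$, because a point with ramification index $\epsilon$ has $\epsilon$ conjugates with the same reduction. The integral of the order of contact of $p_i$ and $p_l$ is at most $h(p_i)+h(p_l)$. Hence
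\begin{equation}\label{coll}
\textstyle\sum\chi(p_i)\le4q'\sum h(p_i).
\end{equation}
By \eqref{bez}, we obtain $\sum h(r_i)\le dh$ and $\sum\chi(r_i)\le4qdh$.

Choose distinct points $b_0,\dots,b_{e+2}$ in four general constant hyperplane sections of $\Gamma$. Their total height is at most $4h$. Write $b_{e+1}=\sum_{i\le e}\alpha_ib_i$ and $b_{e+2}=\sum_{i\le e}\beta_ib_i$. The rational normal curve through these $e+3$ points is unique, so $\Gamma$ is parametrized by
\[
\gamma(X)=\sum_{i=0}^e\alpha_ib_i\prod_{l\ne i}(X-c_l),\qquad c_l=\frac{\alpha_l\beta_0}{\alpha_0\beta_l}.
\]
By Cramer's rule, the tuple $(\alpha_ib_i)_i$ and each $c_l$ have height $O(h)$, so $h(\gamma)=O(eh)$. By \eqref{coll}, $\gamma$ is ramified on a set of measure $O(eh)$. Using a nonzero maximal minor, we see that outside a set of measure $O(e^2h)$ the coefficient matrix of $\gamma$ is unramified and its reduction has rank $e+1$.

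Let $t$ and $a_i$ be the parameters of $x$ and $r_i$. They are finite by the choice of $b_{e+1}$. We have $1\le e\,h(t)+h(\gamma)$ and, inverting a maximal minor, $h(a_i)\le h(r_i)+h(\gamma)$. Outside the set just described, $f$ meets $D$ at every zero of $t-a_i$. If moreover $r_i$ has a reduction of its own, no other $t-a_l$ vanishes there. As $e^2\le d$, we get $\sum_i\overline N(t-a_i)\le\tau+O(qdh)$.

Apply Lemma~\ref{moving}, with $\delta/2$, to $\lfloor q/L\rfloor$ disjoint groups of the $a_i$ and add. This gives
\[
\tau\ge\frac qe\Big((1-\delta/2)(1-L/q)\big(1-O(eh)\big)-O_\delta(edh)\Big).
\]
Since $q/e\ge d-n-1\ge1/c$, the theorem follows for small $c$.
\end{proof}

\section{Existence of jet differentials}\label{secjet}

Assume that $n\ge10$, $d\ge n+2$ and $1/d\le\eps\le1/4$. We use two kinds of maps $\phi\colon\C^m\to\C^{n+1}$, whose variables $u=(u_1,\dots,u_m)$ are grouped in \textsl{blocks}:
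\begin{itemize}
\item[(A)] $\phi(u)=u$, with one block and $m=n+1$;
\item[(B)] $\phi(t,\gamma)=\gamma t$, with blocks $t\in\C^p$ and $\gamma\in\C^{(n+1)\times p}$, where $2\le p\le n+1$ and $m=p(n+2)$.
\end{itemize}
In both cases $m<d^2$. If $Q$ defines a smooth hypersurface, then $Q\circ\phi$ is a submersion wherever $\phi\ne0$.

\begin{thm}\label{jet}
There are $k\le d^{25/\eps}$, $b\ge1/\eps$ and a nonzero polynomial $\sigma(Q;u,u',\dots,u^{(k)})$, in the coefficients of $Q$ and the jet of $u$, with the following properties.
\begin{itemize}
\item[\rm(i)] For each $l$, its total degree in $u_l,\dots,u_l^{(k)}$ is at most $b$.
\item[\rm(ii)] It is homogeneous under rescaling of $z$. Multiplying a block by a function $g(z)$ multiplies $\sigma$ by a power of $g$.
\item[\rm(iii)] Put $b_1=(1-\eps)^2b$. For smooth $Q$ and every holomorphic germ $u$ with $\phi(u(0))\ne0$,
\[
\ord_0\sigma(Q;u)\ge b_1\big(\ord_0Q(\phi(u))-1\big).
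\]
\end{itemize}
\end{thm}

\begin{proof}
We work over the field of rational functions in the coefficients of $Q$ and clear denominators at the end. Put
\[
w_0=d^4,\quad\beta=d^{-12/\eps},\quad q=\exp(-\beta),\quad b=\beta^{-1}\log\beta^{-1},\quad k=\lceil8m/\beta^2\rceil .
\]
Give $u_l^{(i)}$ the weight $w_0+i$. The \textsl{mass} of a graded space $V$ is $\sum_wq^w\dim V_w$ divided by $\prod_{i\ge0}(1-q^{w_0+i})^{-m}$. The ring of all differential polynomials has mass one, so mass is a probability on monomials.

The mean weight is $m\sum_{w\ge w_0}w/(q^{-w}-1)\le2m/\beta^2$. So the monomials of weight greater than $k$ have mass at most $1/4$. If $X$ denotes the degree in $u_l,u_l',\dots$, the mean of $q^{-X}$ is the telescoping product $(1-q^{w_0-1})^{-1}$. So the monomials with $X>b$ have mass at most $\beta/(1-q^{w_0-1})\le2/(w_0-1)$. Thus the polynomials of weight at most $k$ which satisfy (i) have mass at least $1/2$.

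Put $y=Q(\phi(u))$ and $e_0=\lceil1/\eps\rceil\le d$. For $2\le e\le e_0$, let $\Sigma_e$ be the closure of
\[
\{\phi(u)\ne0,\ y=y'=\dots=y^{(e-1)}=0\}
\]
in the space of $(e-1)$-jets. It is a reduced cone of pure dimension $me-e$ and degree at most $(2d)^e$. A reduced projective variety of pure dimension $s$ and degree $\Delta$ has Hilbert function at most $\Delta\binom{a+s}{s}$ in degree $a$ \cite{Cha}. Since all weights are at least $w_0$, the quotient of the ring of differential polynomials by the ideal of $\Sigma_e$ has mass at most
\[
(2d)^e(1-q^{w_0})^e\prod_{i<e}\Big(\frac{1-q^{w_0+i}}{1-q^{w_0}}\Big)^m\le(2d^5\beta)^e\exp\Big(\frac{me^2}{2w_0}\Big)\le2(2d^5\beta)^e .
\]
We require the derivatives $\sigma^{(i)}$ to vanish on $\Sigma_e$ for $i<(1-\eps)(e-1)b$. Differentiation raises the weight by one, so these conditions have mass at most
\[
2\beta^{-1-(1-\eps)(e-1)}\cdot2(2d^5\beta)^e\le4(4d^{10}\beta^\eps)^{e-1}=4(4/d^2)^{e-1}.
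\]
The sum over $e\ge2$ is less than $1/4$. Hence the space $\mathcal S$ of solutions of weight at most $k$ satisfying (i) is nonzero. The conditions say that $\sigma$ has order at least $(1-\eps)(e-1)b$ along every formal arc with $\phi(u(0))\ne0$ and $\ord y\ge e$.

Multiply one block by a unit $g(z)$ and expand $\sigma$ as a polynomial in $g,\dots,g^{(k)}$. Its coefficients lie in $\mathcal S$: along a given arc, consider the lowest order in $z$ among them, and use that the jet of $g$ at $0$ is arbitrary. So jets of units act on $\mathcal S$, and those with value one act unipotently. A nonzero invariant of this unipotent group, homogeneous for the weight and in each block, satisfies (ii).

The loci defining the $\Sigma_e$ form a smooth family over the set of smooth $Q$, so the vanishing holds for every smooth $Q$. Finally, suppose that $\ord_0y=e$ is arbitrary. Using $y$ as a local coordinate, deform $u$ so that this zero splits into $\lceil e/e_0\rceil$ zeros of order at most $e_0$. Since $e-\lceil e/e_0\rceil\ge(1-\eps)(e-1)$, Hurwitz's theorem gives (iii).
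\end{proof}

Call a triple $(u,\kappa,X)$ of germs or of $k$-jets \textsl{admissible} if $\phi(u)=\kappa X$ and $X(0)\ne0$, with $\kappa=1$ in case (A) and $t(0)\ne0$ in case (B). In case (B) one may choose $X$, $\kappa$, $t$ and all columns of $\gamma$ but one freely.

\begin{lem}\label{local}
For smooth $Q$ and admissible germs, $\ord_0\sigma(Q;u)\ge b_1(\ord_0Q(X)-1)$. On compact sets of smooth $Q$ and admissible jets,
\[
|\sigma(Q;u)|\le C\max_{i\le k}|Q(X)^{(i)}|^{\,b_1-1}.
\]
\end{lem}

\begin{proof}
If $\kappa(0)\ne0$, the first assertion is (iii). Otherwise add a small constant to $\kappa$, keeping $X$, and pass to the limit.

For the second, let $\theta$ be the maximum. We may assume that it is small and nonzero. Fix $e$ with $b_1(e-1)/(e+k)\ge b_1-1$, and put $z_0=\theta^{1/(e+k)}$. The jet of $Q(X)$ is that of $(z-z_0)^ev(z)$ for a polynomial $v$ of degree $k$ with bounded coefficients. Using $Q$ as a local coordinate, realize the given jets by admissible maps with $Q(X)=(z-z_0)^ev$, uniformly bounded on a fixed disc. Along them $\sigma$ vanishes to order at least $b_1(e-1)$ at $z_0$. The Schwarz lemma gives the bound at $0$.
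\end{proof}

We can now say which $D$ are \textsl{generic}. Stratify the space of pairs $(Q,\text{jet})$ into finitely many smooth varieties on which $\sigma$ has constant multiplicity. We require $Q$ to be smooth and to be a regular value of the projection of every stratum, for each of the finitely many $\phi$. This holds on a nonempty Zariski open set. The lowest Taylor term of $\sigma$ at a point is invariant under translation by tangent vectors to the stratum. Hence, for generic $Q$, \emph{this term remains nonzero on the subspace where $Q$ is kept fixed.}

\section{Variation of the hypersurface}

Let $P_s$ be the trivial bundle of forms of degree $s$ over $K$, and let $x^s\in P_s^*$ be the evaluation at $x$. A form of degree $a$ acts by contraction $P_s^*\to P_{s-a}^*$. Put $\nu=d^{-3}$. If $B$ is a bundle with $\mu_{\max}(B)\le\nu$ and $W\subset B\otimes P_s^*$, put
\[
h_\nu(W)=\nu\rk W-\deg W\ge0 .
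\]
For a bounded map between such spaces, $h_\nu$ of the source is at least $h_\nu$ of the kernel plus $h_\nu$ of the image. A \textsl{pair of degree $s$} consists of such a $B$ and subspaces $W\subset\hW\subset B\otimes P_s^*$, where $\hW$ contains $g\otimes x^s$ for some $g\ne0$.

\begin{thm}\label{pairs}
Let $D$ be generic, and let $j<d$ satisfy $\binom{n+j}{n}\ge d^{30/\eps}$. Write $x=\phi(u)$ with $u\in K^m$, each block having height at most one. Put $\eta=n+1$ in case {\rm(A)}, $\eta=p+(n+1)p\,h(\gamma)$ in case {\rm(B)}, and $\Lambda=\eta+4\eps\rho+1$. For every $\mu\ge0$ there is a finite family of pairs of degree $d-j$ for which, on average,
\[
h_\nu(\hW)+\mu\rk\hW\le\tau+\Lambda+(m+1)\mu,\qquad h_\nu(W)+\mu\rk W\le\Lambda+m\mu,\qquad\rk(\hW/W)\le1 .
\]
\end{thm}

\begin{proof}
\emph{Step 1: the bundle of variations.} Let $\Xi$ be the space of variations $\xi\in K^m$ of $u$. Its norm is $\|\xi\|/\|x\|$ in case (A), and $\max(\|\xi_t\|\|\gamma\|,\|\xi_\gamma\|\|t\|)/\|x\|$ in case (B). It is a sum of line bundles of nonnegative degree. Put $y=Q(x)$. Let $L_0$ be $K$ with the norm $|w|\,\|x\|/\|(x,\,xy'/y-d\cdot x')\|$. Its unit ball allows a simple pole exactly where $f$ meets $D$, and its boundary norm is $\asymp|w|$. Thus $\deg L_0=\tau$.

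Let $\mathcal T_k\subset J_k\Xi\oplus J_kL_0\oplus P_d$ be defined by the equation
\begin{equation}\label{lin}
dQ_x(d\phi_u\,\xi)+G(x)=yw
\end{equation}
and its first $k$ derivatives, in which the coefficients of $G$ are treated as constants. Its dual is
\[
E_k=\big((J_k\Xi)^*\oplus(J_kL_0)^*\oplus P_d^*\big)/\mathcal N_k ,
\]
where $\mathcal N_k$ is spanned by these $k+1$ equations. Each term of \eqref{lin} is a bounded map to $f^*\mathcal O(d)$, so $\deg\mathcal N_k\ge-(k+1)d$. Eliminating $w$, we regard $E_k$ as the space of linear forms in $G$ and the $\xi_l^{(i)}$. Lemma~\ref{sff}, applied to inverse images in the direct sum, shows that for all real $a$
\begin{equation}\label{stable}
E_k^{\ge a}+\partial E_k^{\ge a}\subset E_{k+1}^{\ge a}.
\end{equation}

\emph{Step 2: the lowest term of $\sigma$.} Let $\sigma_*$ be the lowest nonzero homogeneous part of $\sigma(Q+G;u+\xi)$, as a polynomial in $(\xi,G)$ over $K$. It lies in a symmetric power of $E_k$. We claim that
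\begin{equation}\label{degsigma}
\deg(K\sigma_*)\ge b\big((1-3\eps)\rho-\eta\big).
\end{equation}
At a given place, divide $x$ and each block of $u$ by a largest coordinate. This gives an admissible triple $(\bar u,\kappa,\bar x)$ with $|\kappa|\lesssim1$. Put $\bar y=Q(\bar x)$. The unit ball of $J_k\Xi$ becomes the set of variations $\kappa\zeta$ of $\bar u$ with $\|\zeta\|\le1$. We have $\phi(\bar u+\kappa\zeta)=\kappa X(\zeta)$, where $X(\zeta)=\bar x+\zeta$ in case (A) and $X(\zeta)=\bar x+d\phi_{\bar u}\zeta+\kappa\phi(\zeta)$ in case (B). The map $\zeta\mapsto Q(X(\zeta))$ is a submersion at $0$, even if $\kappa$ vanishes.

Let $R=(\ord\bar y-1)_+$ at interior places and $R=-\log|\bar y|$ at boundary places. The First Main Theorem gives $\int R=\rho$. Let $\bar\sigma_*$ be the lowest term computed at $\bar u$. By (i) and (ii), $\int\log\|\sigma_*\|\le\int\log\|\bar\sigma_*\|+b\eta$. Since $b_1-1\ge(1-3\eps)b$, it suffices to show that $\|\bar\sigma_*\|\lesssim\exp(-(b_1-1)R)$.

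Consider an interior place, say $z=0$, with $e=\ord\bar y$. The coefficients of $\bar\sigma_*$ are holomorphic, which settles the case $e\le1$. Let $e\ge2$. Take a solution of \eqref{lin} with $\zeta$ holomorphic, $G$ constant and $w$ having at most a simple pole. Then $\bar yw$ is the derivative at $\lambda=0$ of a family $y_\lambda$, with $y_0=\bar y$, having a moving zero of order $e$. The implicit function theorem gives $\zeta_\lambda=\lambda\zeta+O(\lambda^2)$ with $(Q+\lambda G)(X(\zeta_\lambda))=y_\lambda$. By Lemma~\ref{local}, $\sigma(Q+\lambda G;\bar u+\kappa\zeta_\lambda)$ has order at least $b_1(e-1)$ at the moving zero. Divide by $\lambda$ raised to the degree of $\sigma_*$ and let $\lambda\to0$. Then $\bar\sigma_*$ has order at least $b_1(e-1)$ on the jet of our solution. These jets form a $\C$-vector space. They generate the local module of $\mathcal T_k$, because \eqref{lin} can be solved for one coordinate of $\zeta$. Polarization gives the required bound.

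At a boundary place, rescale $z$ so that the jets of $\bar u,\kappa,\bar x$ and the ratios $\bar y^{(i)}/\bar y$ become bounded. By the logarithmic derivative lemma this costs a factor $\asymp1$. Take $(\zeta,w,G)$ in the unit ball of $\mathcal T_k$. The implicit function theorem in the space of jets gives $\zeta_\lambda=\lambda\zeta+O(\lambda^2)$, on a disc of fixed radius, with $(Q+\lambda G)(X(\zeta_\lambda))=\bar y(1+\lambda w)$. By Lemma~\ref{local}, $\sigma$ is $O(|\bar y|^{b_1-1})$ on this disc. Cauchy's inequality completes the proof of \eqref{degsigma}.

\emph{Step 3: a large positive subspace.} By \eqref{tensor}, $\sigma_*$ is a sum of products of elements of spaces $E_k^{\ge a_i}$ with $\sum a_i\ge\deg(K\sigma_*)$. Now set $G=0$. By genericity $\sigma_*$ remains nonzero. Order the variables $\xi_l^{(i)}$ first by $i$ and then by $l$, and order monomials lexicographically. Choose a basis of their span which is adapted to the image filtration and has distinct leading variables. Let $w_l$ be the maximum of $0$ and the filtration levels of the basis vectors whose leading variable has lower index $l$.

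Distinct monomials in this basis have distinct leading monomials. So the leading monomial of $\sigma_*|_{G=0}$ is that of a product of basis vectors of total level at least $\deg(K\sigma_*)$. By (i), at most $b$ factors have any given lower index. Hence $\sum_lw_l\ge(1-3\eps)\rho-\eta$.

Put $N=\lceil k/\eps\rceil$. The operator $\partial$ turns the leading variable $\xi_l^{(i)}$ into $\xi_l^{(i+1)}$. So \eqref{stable} gives $\rk E_N^{\ge a}\ge(N-k+1)\,\#\{l:w_l\ge a\}$ for $a>0$. Put $\mu'=\mu+\nu$ and $U=E_N^{\ge\mu'}$. Integrating over $a\ge\mu'$, we find
\begin{equation}\label{bigU}
\deg U-\mu'\rk U\ge(N+1)\big((1-4\eps)\rho-\eta-m\mu'\big).
\end{equation}

Let $\hU$ be the inverse image of $U$ in the direct sum, and let $\hU_0$ be the kernel of the surjection $\hU\to(J_NL_0)^*$. Then
\[
\deg\hU\ge\deg U-(N+1)d,\qquad\deg\hU_0\ge\deg U-(N+1)\rho,\qquad\rk\hU_0=\rk U .
\]
Let $V\subset\widehat V\subset P_d^*$ be the projections of $\hU_0\subset\hU$. The other summands have nonpositive slopes, so projecting does not decrease degrees. As $(m+1)\nu\le1$, \eqref{bigU} shows that $V\subset\widehat V$ satisfy the three inequalities of the theorem with right sides multiplied by $N+1$. Moreover $\widehat V$ contains $x^d,\partial x^d,\dots,\partial^Nx^d$.

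\emph{Step 4: removing the derivatives.} Let $M_i\subset P_j$ be the annihilator of $x^j,\dots,\partial^{i-1}x^j$, and put $A_i=M_i^{\ge-\nu}$. These spaces decrease, and $A_0=P_j$. The usual estimate for Wronskians gives $\deg M_i\ge-ij$. So $A_i$ has codimension at most $i+ij/\nu$ in $P_j$. For $i\le N$ this is less than $d^{30/\eps}$, so $A_i\ne0$.

For $i\le N$, the restriction $g_i$ of $\partial^ix^j$ to $A_i$ is nonzero. Otherwise $A_i\subset M_{i+1}$, whence $\partial A_i\subset M_i$, and Lemma~\ref{sff} gives $\partial A_i\subset A_i$. An echelon basis of $A_i$ would then consist of constant forms vanishing at $x$, contrary to nondegeneracy.

Let $\widehat V_i\subset\widehat V$ be the subspace killed by contraction with $A_i$, so that $\widehat V_0=0$. Contraction gives a bounded injection
\[
\widehat V_{i+1}/\widehat V_i\longrightarrow A_i^*\otimes P_{d-j}^* .
\]
Let $\hW_i$ be its image, and $W_i$ the image of $V\cap\widehat V_{i+1}$. By the Leibniz rule, $\partial^ix^d$ lies in $\widehat V_{i+1}$ and maps to $g_i\otimes x^{d-j}$. So we obtain pairs for $0\le i\le N$. The last quotient $\widehat V/\widehat V_{N+1}$ embeds in $A_{N+1}^*\otimes P_{d-j}^*$ in the same way. Therefore $\sum h_\nu(\hW_i)\le h_\nu(\widehat V)$ and $\sum h_\nu(W_i)\le h_\nu(V)$. The same inequalities hold for the ranks and for the codimensions. The theorem follows.
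\end{proof}

\section{Existence of a moving rational curve}

For $W\subset B\otimes P_s^*$ and a general constant linear form $\ell$, let $Z_i(W)$ be the kernel of $\ell$ on $\ell^{s-i}W\subset B\otimes P_i^*$, for $0\le i\le s$. Then
\begin{equation}\label{sumZ}
\textstyle\rk W=\sum_i\rk Z_i(W),\qquad h_\nu(W)\ge\sum_ih_\nu(Z_i(W)).
\end{equation}

\begin{lem}\label{contract}
For a pair of degree $s$, let $i_0$ be the largest index with $Z_{i_0}(\hW)\ne0$. Then $h_\nu(\hW)\ge s-i_0$, and $P_1\cdot Z_i(\hW)\subset Z_{i-1}(\hW)$ for $i\ge1$. In particular $h_\nu(\hW)+\rk\hW>s$.
\end{lem}

\begin{proof}
Take a basis $w_1=g\otimes x^s,w_2,\dots,w_r$ of $\hW$. The polynomial $\ell\mapsto\bigwedge_l\ell^{s-i_0}w_l$ is nonzero and divisible by $\ell(x)^{s-i_0}$. By Gauss's lemma the quotient spans a line of degree at least $\deg\hW+s-i_0$. By \eqref{tensor} this degree is at most $r\nu$, which proves the first claim.

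An element of $Z_i(\hW)$ has the form $\ell^{s-i}w$, where $w\in\hW$ can be taken to depend rationally on $\ell$ with $\ell^{s-i+1}w=0$. Differentiating in the direction $\ell'$ gives $(s-i+1)\ell'\ell^{s-i}w=-\ell^{s-i+1}\dot w$. This proves the second claim. It implies $Z_i(\hW)\ne0$ for all $i\le i_0$, so $r>i_0$.
\end{proof}

\begin{lem}\label{curve}
Let $a_1\le a_2$ be positive integers. If a pair of degree $s$ satisfies
\[
h_\nu(\hW)+\frac4{a_1}\rk\hW<s-3a_2,
\]
then $x$ lies on an integral curve over $K$ of degree at most $a_1$ and height at most $2/a_2$.
\end{lem}

\begin{proof}
The space $M\subset P_{a_2}$ of forms vanishing at $x$ has degree $-a_2$. So $I=M^{\ge-2/a_1}$ has codimension at most $1+a_1a_2/2<\binom{a_2+2}2$ in $P_{a_2}$.

Let $\pi$ be a constant projection to $\PP^2$. The ternary forms of degree $a$ vanishing at $\pi x$ form a space of rank $a(a+3)/2$ and degree at least $-a$. The first step $I_a^\pi$ of its Harder--Narasimhan filtration has slope at least $-2/a$. Thus $I_a^\pi P_{a_2-a}\subset I$ for $a=a_1,a_2$. In particular the zero set $V(I)$ has dimension at most one.

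Choose $\pi$ general with respect to $x$ and the finitely many integral curves in $V(I)$, and satisfying \eqref{proj} for them. Let $F_0$ be the greatest common divisor of $I_{a_2}^\pi$. Gauss's lemma gives $h(F_0)\le2/a_2$. The plane equation of each of these curves divides both $F_0$ and a form of degree $a_1$. So it remains to show that one of the curves contains $x$.

Suppose not. Let $F_1$ be the largest factor of $F_0$ which does not vanish at $\pi x$, and let $\mathcal I$ be the ideal generated by $I$ and $I_{a_2}^\pi/F_1$. Then $V(\mathcal I)$ is finite. Let $H$ be the Hilbert function of the quotient by $(\mathcal I,\ell)$. Green's restriction theorem and our bound on the codimension give $H(a_2)\le a_2$. By Macaulay's theorem $H$ is nonincreasing from degree $a_2$ on. By Gotzmann's persistence theorem, if it takes the same value twice in this range then it keeps that value forever. (For these theorems see \cite[4.2.10, 4.2.12, 4.3.3]{BH}.) Since $H$ is eventually zero, $H(i)=0$ for $i\ge2a_2$.

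Let $W'\subset\hW$ be the subspace killed by $I$, and put $W''=F_1W'$. The quotient $\hW/W'$ embeds in $I^*\otimes B\otimes P_{s-a_2}^*$, whose slopes are at most $\nu+2/a_1$. Also $h(F_1)\le2/a_1$. Hence $h_\nu(W'')\le h_\nu(\hW)+(4/a_1)\rk\hW$. But $W''$ contains $g\otimes x^{s-\deg F_1}$ and is killed by $\mathcal I$, so $Z_i(W'')=0$ for $i\ge2a_2$. Lemma~\ref{contract} gives $h_\nu(W'')\ge s-3a_2$, a contradiction.
\end{proof}

\begin{lem}\label{oncurve}
Let $\Gamma\ni x$ be a geometrically integral curve over $K$ of degree $e$ and height $h$. For a pair of degree $s$, put $\Phi=s-h_\nu(\hW)-h\rk\hW$.
\begin{itemize}
\item[\rm(a)] We have $\Phi\le2e+(\rk\hW)/e$.
\item[\rm(b)] If $\Phi\ge100(e+\rk(\hW/W))$, then $h_\nu(W)+h\rk W\ge\Phi^2h/5$.
\end{itemize}
\end{lem}

\begin{proof}
Choose $\pi=(\ell,\ell_1,\ell_2)$ and $F$ as in \eqref{proj}. Over any model on which it is defined, $\{F=0\}$ is irreducible and dominates $\PP^2$, since $f$ is nondegenerate. The field $K$ is countably generated over $\C$, so by Bertini's theorem we may assume that $F|_{\ell=0}$ is irreducible over $K$.

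Restrict the elements of $W$ and $\hW$ to ternary forms, and let $W^0\subset\hW^0$ be the kernels of $F$ on the images. As in the preceding proof, this increases $h_\nu$ by at most $h$ times the rank. It does not increase ranks or the codimension. We may take $\ell$ general for these two spaces. Lemma~\ref{contract}, applied in three variables, shows that the index $i_0$ of $\hW^0$ is at least $\Phi$.

Let $R_i$ be the space of ternary forms of degree $i$ modulo $(F,\ell)$. Then $Z_i(\hW^0)\subset B\otimes R_i^*$. For $i\ge e-1$, $R_i$ is identified with a field $K(\theta)$ of degree $e$ over $K$, and $\ell_1,\ell_2$ act as $1,\theta$. Lemma~\ref{contract} gives $Z_{i-1}\supset Z_i+\theta Z_i$ for $i\ge e$. Hence
\[
\rk Z_i(\hW^0)\ge e\qquad(e\le i\le i_0-e),
\]
and (a) follows from \eqref{sumZ}.

For $i\ge e-1$, the bundle $R_i$ has rank $e$ and degree $(i-e+1)h$. For $i\ge2e$, take the first Harder--Narasimhan step of $R_{i-e+1}$. Its product with the binary forms of degree $e-1$ is all of $R_i$, because $K(\theta)$ is a field. So $\mu_{\min}(R_i)\ge(i-2e)h/e$, and
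\[
h_\nu(Z_i(W^0))\ge\frac{(i-2e)h}e\rk Z_i(W^0).
\]
Sum over $\Phi/2\le i\le\Phi-e$. In this range $i-2e\ge0.48\,\Phi$. By \eqref{sumZ}, the ranks add up to at least $0.48\,\Phi e-\rk(\hW/W)\ge0.47\,\Phi e$. This proves (b).
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Implied constants depend only on $\delta$. We first choose $C_0$ large in terms of $\delta$, and then $C\ge C_0/\delta$ large in terms of $C_0$. Put
\[
\eps=1/\sqrt n,\qquad j=\lceil200\,d/\sqrt n\rceil .
\]
With $a=\lceil120\sqrt n\rceil$, we have $(n+j)/a\ge\max(\sqrt n/121,\,d/n)\ge d^{1/4}$. So $\binom{n+j}n\ge\binom{n+j}a\ge d^{30/\eps}$, and Theorem~\ref{pairs} applies to generic $D$. Suppose that $\tau\le(1-\delta)(d-n-1)$. Then
\begin{equation}\label{contra}
\rho\ge\delta d,\qquad\rho\ge n+C_0\sqrt n .
\end{equation}

\emph{The degree is $O(n)$.} Case (A) of Theorem~\ref{pairs} with $\mu=1$, together with Lemma~\ref{contract}, gives $\rho\le2n+O(d/\sqrt n)$. Hence $d=O(n)$, and both $j$ and $\eps\rho$ are $O(\sqrt n)$.

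\emph{There is a curve through $x$.} Put $a_1=\lceil16\sqrt n/C_0\rceil$ and $a_2=\lceil C_0\sqrt n/8\rceil$. Case (A) with $\mu=4/a_1$ gives a pair with
\[
h_\nu(\hW)+\mu\rk\hW\le d-\tfrac34C_0\sqrt n+O(\sqrt n)<d-j-3a_2 .
\]
By Lemma~\ref{curve}, $x$ lies on a curve $\Gamma$ whose degree $e$ and height $h$ satisfy
\[
e=O(\sqrt n/C_0),\qquad eh=O(C_0^{-2}).
\]
By Lemma~\ref{span}, $\Gamma$ is geometrically irreducible, and its span $\Pi$ has dimension $p\le e+1$ and height at most $2h$. Let the columns of $\gamma$ be an echelon basis of $\Pi$. Then $h(\gamma)\le2h$, and $x=\gamma t$, where $t$ consists of $p$ coordinates of $x$. So case (B) applies, with $m=p(n+2)$ and
\[
\Lambda+(m+1)h=O(\sqrt n+neh).
\]
In particular this quantity is at most $n/10$.

\emph{The height is $O(n^{-3/2})$.} Use case (B) with $\mu=h$. The average of $h_\nu(\hW)+h\rk\hW$ is at most $d-0.9n$. So this number is at most $d-0.8n$ for a proportion at least $n/(10d)$ of the pairs. By the other two averages, one of these pairs also satisfies
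\[
h_\nu(W)+h\rk W=O(\sqrt n+neh),\qquad\rk(\hW/W)=O(1).
\]
For it, $\Phi\ge0.8n-j\ge n/2$. Lemma~\ref{oncurve}(b) gives $n^2h=O(\sqrt n+neh)$. As $e\le\sqrt n$, we conclude that $h=O(n^{-3/2})$.

\emph{The curve is a rational normal curve.} Use case (B) with $\mu=h+1/e$. Lemma~\ref{oncurve}(a) gives
\[
d-j-2e\le\tau+\Lambda+(m+1)(h+1/e),
\]
that is, $\rho\le(n+2)p/e+O(\sqrt n)$. By \eqref{contra} we must have $p=e+1$. Thus $\Gamma$ has degree $e$ and spans a $\PP^e$, so it is a rational normal curve.

Finally $e^2\le d$ and $edh=O(1/C_0)$. For large $C_0$, Theorem~\ref{rnc} gives $\tau>(1-\delta)(d-n-1)$. This contradiction completes the proof.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{Abe} T. Abe, \emph{Lang--Vojta conjecture over function fields for very general log projective spaces}, arXiv:2606.14074.
\bibitem{BK} G. B\'erczi, F. Kirwan, \emph{Non-reductive geometric invariant theory and hyperbolicity}, Invent. Math. 235 (2024).
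\bibitem{BD} D. Brotbek, Y. Deng, \emph{Kobayashi hyperbolicity of the complements of general hypersurfaces of high degree}, Geom. Funct. Anal. 29 (2019).
\bibitem{BH} W. Bruns, J. Herzog, \emph{Cohen--Macaulay rings}, revised edition, Cambridge University Press, 1998.
\bibitem{Cad} B. Cadorel, \emph{Hyperbolicity of generic hypersurfaces of polynomial degree via Green--Griffiths jet differentials}, arXiv:2406.19003.
\bibitem{Car} H. Cartan, \emph{Sur les z\'eros des combinaisons lin\'eaires de $p$ fonctions holomorphes donn\'ees}, Mathematica (Cluj) 7 (1933).
\bibitem{Cha} M. Chardin, \emph{Une majoration de la fonction de Hilbert et ses cons\'equences pour l'interpolation alg\'ebrique}, Bull. Soc. Math. France 117 (1989).
\bibitem{CR} I. Coskun, E. Riedl, \emph{Algebraic hyperbolicity of the very general quintic surface in $\PP^3$}, Adv. Math. 350 (2019).
\bibitem{Dar} L. Darondeau, \emph{On the logarithmic Green--Griffiths conjecture}, Int. Math. Res. Not. (2016).
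\bibitem{Dem} J.-P. Demailly, \emph{Holomorphic Morse inequalities and the Green--Griffiths--Lang conjecture}, Pure Appl. Math. Q. 7 (2011).
\bibitem{FW} G. Faltings, G. W\"ustholz, \emph{Diophantine approximations on projective spaces}, Invent. Math. 116 (1994).
\bibitem{GKP} D. Greb, S. Kebekus, T. Peternell, \emph{Movable curves and semistable sheaves}, Int. Math. Res. Not. (2016).
\bibitem{GHX1} B. Guo, L. Hou, S.-Y. Xie, \emph{Kobayashi hyperbolicity conjecture}, arXiv:2612.13488.
\bibitem{GHX2} B. Guo, L. Hou, S.-Y. Xie, \emph{A sharp second main theorem for entire curves on surfaces}, arXiv:2612.40979.
\bibitem{HVX} D. T. Huynh, D.-V. Vu, S.-Y. Xie, \emph{Entire holomorphic curves into projective spaces intersecting a generic hypersurface of high degree}, Ann. Inst. Fourier 69 (2019), arXiv:1704.03358.
\bibitem{NW} J. Noguchi, J. Winkelmann, \emph{Nevanlinna theory in several complex variables and Diophantine approximation}, Springer, 2014.
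\bibitem{Sel} H. L. Selberg, \emph{Algebroide Funktionen und Umkehrfunktionen Abelscher Integrale}, Avh. Norske Vid.-Akad. Oslo 8 (1934).
\bibitem{Siu} Y.-T. Siu, \emph{Hyperbolicity in complex geometry}, in: The legacy of Niels Henrik Abel, Springer, 2004.
\bibitem{Ste} N. Steinmetz, \emph{Eine Verallgemeinerung des zweiten Nevanlinnaschen Hauptsatzes}, J. Reine Angew. Math. 368 (1986).
\bibitem{Voi} C. Voisin, \emph{On a conjecture of Clemens on rational curves on hypersurfaces}, J. Differential Geom. 44 (1996).
\bibitem{Yam} K. Yamanoi, \emph{The second main theorem for small functions and related problems}, Acta Math. 192 (2004).
\end{thebibliography}
\end{document}
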